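\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{trm}{Theorem}[section]
\newtheorem{prop}[trm]{Proposition}
\newtheorem{lm}[trm]{Lemma}
\newtheorem{cor}[trm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\LL{\mathcal{L}}
\def\V{\mathcal{V}}
\def\Y{\mathcal{Y}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\T{\mathcal{T}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Vol}{Vol}

\title{Asymptotics for linear patterns of primes on ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a positive definite integral quadratic form in $d\geq5$ variables. We prove the Hardy--Littlewood formula for
$$\sum_{n\in\Z^d,\ Q(n)=N}\ \prod_{i=1}^t\Lambda(\psi_i(n))$$
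for every system of $t\leq 1+(d-2)^2/4$ affine-linear forms of finite complexity. The number of primality conditions may thus grow quadratically with the dimension, although the variety contains no line. The formula also holds for several families of arbitrarily large systems, such as arithmetic progressions of any length when $d\geq7$, and any collection of forms involving two variables each when $d\geq14$. For $t\leq1+(d-1)^2/4$ we prove a local-to-global principle. In particular, Hua's theorem on five squares of primes extends to all positive definite forms in five or more variables.

The main tool is a Cauchy--Schwarz argument in which rational reflections take the place of translations.
\end{abstract}

\maketitle

\section{Introduction}
Linear patterns in the primes are counted by the following theorem of Green, Tao and Ziegler \cite{GT,MN,GTZ}. The notation is recalled in Section \ref{sec:prelim}.

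\begin{trm}\label{GTZ}
Let $(\psi_1,\ldots,\psi_t)$ be a system of affine-linear forms on $\Z^d$ of finite complexity, and let $K\subset[-X,X]^d$ be a convex body on which they are positive. Then
$$\sum_{n\in\Z^d\cap K}\prod_{i=1}^t\Lambda(\psi_i(n))=\Vol(K)\prod_p\E_{a\in(\Z/p\Z)^d}\prod_{i=1}^t\Lambda_p(\psi_i(a))+o(X^d).$$
\end{trm}

Much later work asks what remains of this theorem in a nonlinear setting. Bienvenu \cite{Bi}, building on Matthiesen \cite{Ma}, allowed side conditions $\psi(n)=f(x,y)$, where $f$ is a positive definite binary quadratic form. Tao and Ziegler \cite{TZ} counted polynomial progressions whose polynomials have distinct parts of top degree. In both cases some of the variables occur only linearly, and the proofs rest on translating those variables. Linear forms have also been combined with prime values of a quadratic form; see Green and Sawhney \cite{GS} and Achenjang and Woo \cite{AW}.

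In this paper we restrict $n$ to an ellipsoid $Q(n)=N$. No variable occurs linearly, and no translation is available. This problem has been studied mostly for the coordinate forms $\psi_i(n)=n_i$. Hua \cite{Hua} treated sums of five squares, and Green and Peluse \cite{GP} recently proved solubility for sums of four squares. For non-diagonal $Q$, under various hypotheses, there are results in ten variables by Liu \cite{Liu}, in nine by Zhao \cite{Zh}, in eight by Green \cite{Gr} and Kowalska \cite{Ko}, and in seven in the preprint \cite{Seven}. To our knowledge, no earlier result on an ellipsoid allows the number of arbitrary forms to exceed the number $d$ of variables. Theorem \ref{main} allows about $d^2/4$ arbitrary forms, and any number of suitably structured ones.

\subsection{Preliminaries}\label{sec:prelim}
We write $\Lambda$ for the von Mangoldt function and $\tau$ for the divisor function. Both vanish at rationals that are not positive integers. For a prime $p$ we put $\Lambda_p(n)=\frac p{p-1}1_{p\nmid n}$. We write $\E$ for an average, $[X]=\{1,\ldots,X\}$ and $e(x)=e^{2\pi ix}$. The letter $c$ denotes a small positive constant, which may change from line to line.

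The linear part of an affine-linear form $\psi$ is denoted by $\dot\psi$. A system has \emph{finite complexity} if its linear parts are nonzero and pairwise non-proportional. For a set $I$ of indices, let
$$\ker I=\{x\in\Q^d:\dot\psi_i(x)=0\text{ for all }i\in I\}.$$

Throughout, $Q(x)=B(x,x)$ is a fixed positive definite quadratic form with integer coefficients in $d\geq5$ variables, where $B$ is symmetric and bilinear. Orthogonality always refers to $B$. We set
$$S_N=\{n\in\Z^d:Q(n)=N\}.$$
Implied constants may depend on $Q$ and on the number of forms.

\begin{dfn}
A system is \emph{layered} if its indices can be partitioned into classes $I_1,\ldots,I_r$, possibly empty, such that
$$\dim\ker I_j\geq 2j+1\quad(j<r),\qquad \dim\ker I_r\geq 2r.$$
It is \emph{weakly layered} if, after deleting at most one form, there is a partition with $\dim\ker I_j\geq2j$ for all $j\leq r$.
\end{dfn}

Since $\dim\ker I\geq d-|I|$, any system of at most $1+r(d-2-r)$ forms is layered, and any system of at most $1+r(d-1-r)$ forms is weakly layered, provided $2r\leq d$. The best choices of $r$ give the numerical conditions below.

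\subsection{The main theorems}
\begin{trm}\label{main}
Let $\Psi=(\psi_1,\ldots,\psi_t):\Z^d\to\Z^t$ be a system of affine-linear forms of finite complexity, with linear coefficients bounded by $L$ and constant terms bounded by $L\sqrt N$. Suppose that
$$t\leq1+(d-2)^2/4,$$
or more generally that $\Psi$ is layered. Then
\begin{equation}\label{asymp}
\sum_{n\in S_N}\prod_{i=1}^t\Lambda(\psi_i(n))=\beta_\infty\prod_p\beta_p+O\big(N^{d/2-1}\exp(-(\log N)^c)\big),
\end{equation}
where
$$\beta_\infty=\int_{\substack{Q(x)=N\\ \psi_1(x),\ldots,\psi_t(x)>0}}\frac{d\sigma(x)}{|\nabla Q(x)|},\qquad
\beta_p=\lim_{m\to\infty}p^m\E_{a\in(\Z/p^m\Z)^d}1_{Q(a)=N}\prod_{i=1}^t\Lambda_p(\psi_i(a)).$$
Here $\sigma$ is surface measure, and $c>0$ and the implied constant depend only on $Q,t,L$.
\end{trm}

We have $\beta_\infty\ll N^{d/2-1}$, and $\beta_p=1+O(p^{-2})$ by Lemma \ref{lm:betap}. If we ask only for the existence of solutions, we can save one variable.

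\begin{trm}\label{second}
Let $\Psi$ be as in the first sentence of Theorem \ref{main}. Suppose that
$$t\leq1+(d-1)^2/4,$$
or more generally that $\Psi$ is weakly layered. Let $\delta>0$. If $\beta_\infty\prod_p\beta_p\geq\delta N^{d/2-1}$ and $N$ is large in terms of $Q,t,L,\delta$, then there are at least $N^{d/2-1}(\log N)^{-C}$ points $n\in S_N$ at which every $\psi_i(n)$ is prime. Here $C=C(Q,t,L)$.
\end{trm}

\subsection{Progressions and prime coordinates}
Let $Q_0$ be positive definite in $m\geq3$ variables, and let $R_f$ be the representation function of a positive definite binary form $f$. Any system on $\Z^m$ becomes layered, with $r=1$, when regarded as a system on $\Z^{m+2}$. Theorem \ref{main} therefore evaluates
$$\sum_{n\in\Z^m}R_f(N-Q_0(n))\prod_{i=1}^t\Lambda(\psi_i(n))$$
for every system of finite complexity. This is a sum of the kind studied in \cite{Bi}, with a quadratic argument in $R_f$. With $r=2$ we can require the two remaining variables to be prime as well.

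\begin{cor}\label{cor:ap}
Let $k\geq2$, and let $\Psi$ consist of $n_1,\ldots,n_d$ and the forms $n_1+j(n_2-n_1)$ for $2\leq j<k$. Then \eqref{asymp} holds if $d\geq7$, and the conclusion of Theorem \ref{second} holds if $d\geq5$.
\end{cor}
\begin{proof}
If $d\geq7$, put the last three coordinates in $I_2$ and all other forms in $I_1$. If $d\geq5$, delete $n_d$, put $n_{d-1}$ in $I_2$, and put all other forms in $I_1$.
\end{proof}

\begin{cor}
Let $d\geq5$. If $N$ is large and $Q(x)=N$ has a solution in $p$-adic units for every $p$, then it has a solution in primes.
\end{cor}
\begin{proof}
Take $k=2$ in Corollary \ref{cor:ap}. Here $\beta_\infty\gg N^{d/2-1}$. At a solution in units, the $p$-adic valuation of $\nabla Q$ is at most that of $\det(2B)$. Hensel's lemma gives $\beta_p\gg_p1$ uniformly in $N$, and hence $\prod_p\beta_p\gg1$.
\end{proof}

\subsection{Forms involving few variables}
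\begin{cor}
Let $s\geq1$ and $d\geq(s+1)(s+3)-1$. Then \eqref{asymp} holds for any number of forms, as in the first sentence of Theorem \ref{main}, provided each involves at most $s$ variables.
\end{cor}
\begin{proof}
Let $r=s+1$ and choose disjoint sets of variables of sizes $3,5,\ldots,2r-1$ and $2r$. Each form misses one of these sets, and we assign it to the corresponding class.
\end{proof}

For example, on any ellipsoid in at least $14$ variables we can count the points for which all the $n_i$ and all the $n_i+n_j+1$ with $i<j$ are prime. This is an analogue of the patterns considered by Balog \cite{Ba}.

\subsection{The scope of the method}
One expects \eqref{asymp} for every system of finite complexity as soon as $d\geq5$. We do not prove this. Each class of forms that we remove uses up two dimensions, which limits the argument to about $d^2/4$ arbitrary forms.

The only deep input is Theorem \ref{unif}, on the Gowers uniformity of the primes. Its sources are preprints. In particular it uses the recent proof that there are no Siegel zeros.

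\subsection{Overview of the general strategy}
Suppose that the forms of one class vanish on a three-dimensional space $U$. They are then unchanged by the reflection in any vector $v\in U$. There are about $V^3$ integer vectors of size $V$ in $U$, and each reflection is integral on a lattice of index about $V^2$. So a typical point of $S_N$ is sent back into $S_N$ by many of these reflections. We can average over them and remove the class by the Cauchy--Schwarz inequality. The other forms are doubled, but the kernel of each class loses at most two dimensions, so the step can be repeated. When only one class is left, a last application removes the quadratic equation itself.

Moving integer points on spheres by rational isometries goes back to Linnik \cite{Lin}. Following a variance estimate by Cauchy--Schwarz is the scheme of K\'atai's criterion \cite{Ka}. The closest earlier argument is that of Green and Peluse \cite{GP}. They average over rotations of a plane, which requires restricting to a sparse sublattice. They report a related simultaneous proof by Ding, Li, Liu, Sun and Zhao, and a similar construction appears in Sun \cite{Sun}. Reflections in three dimensions need no such restriction, which is why we obtain an asymptotic formula. For Theorem \ref{second} we borrow the plane rotations of \cite{GP} and use them in several orthogonal planes at once.

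Section 2 reduces Theorem \ref{main} to Proposition \ref{reduction}, which is proved in Section 3. Section 4 proves Theorem \ref{second}. The appendices treat the local factors and the sieve.

\section{Proof of Theorem \ref{main}}
We take $N$ large. Fix an integer $X\asymp\sqrt N$ such that $|\psi_i(x)|\leq X$ for all $i$ and all real $x$ with $Q(x)=N$. Put
$$\LL=\log X,\qquad w=\exp(\LL^{1/10}).$$

\subsection{A model for the primes}
Let $\nu_z(n)=\prod_{p\leq z}\Lambda_p(n)$ for positive integers $n$, and let $\nu_z=0$ elsewhere. Thus $\nu_z\ll\log z$. The Gowers norms $U^k[X]$ are as in \cite[Appendix B]{GT}.

\begin{trm}\label{unif}
For each $k\geq2$ there is $\gamma_k>0$ such that $\|\Lambda-\nu_w\|_{U^k[X]}\ll_k\exp(-\LL^{\gamma_k})$.
\end{trm}

Leng \cite[Section 5]{Le} proved this, using the inverse theorem of \cite{LSS}, with $\nu_w$ corrected by the contribution of a possible Siegel zero. That correction is absent for large $X$, since Dirichlet $L$-functions have no zeros with $\Re s>7/8$ \cite{OAI}. The case $k=3$ is \cite[Proposition 1.3]{GP}.

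\subsection{Reduction of the main theorem}
The induction produces forms with large rational coefficients, so we need a uniform statement.

\begin{dfn}
An \emph{$H$-form} is a non-constant affine-linear form $\psi$ whose linear coefficients are rationals of height at most $H$, such that $\psi(0)\in\Z$ and $|\psi(x)|\leq X$ for all real $x$ with $Q(x)=N$.
\end{dfn}

We always assume $\LL\leq H\leq X$, so that powers of $\LL$ can be absorbed in $H^{O(1)}$. For a set $I$ of indices, write
$$\Pi_I(x)=\prod_{i\in I}\Lambda(\psi_i(x)),\qquad \Pi^z_I(x)=\prod_{i\in I}\nu_z(\psi_i(x)).$$

\begin{prop}\label{reduction}
For all $t,s\geq0$ there is $c\in(0,1/10)$ with the following property. Let $\psi_1,\ldots,\psi_{t+s}$ be $H$-forms that take integer values on a lattice $M\subset\Z^d$ of index at most $H$. Suppose that $(\psi_1,\ldots,\psi_t)$ is layered and has finite complexity. Put $R=\{t+1,\ldots,t+s\}$. Then, for $2\leq z\leq\exp(\LL^c)$,
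$$\sum_{x\in S_N\cap M}\big(\Pi_{[t]}(x)-\Pi^z_{[t]}(x)\big)\Pi^z_R(x)\ll H^{O(1)}z^{-c}X^{d-2}.$$
\end{prop}

No independence is required of the forms indexed by $R$. Since $|S_N|\ll X^{d-2}$ by Lemma \ref{lm:equi}, the proposition is trivial unless $H$ is less than a small power of $z$.

\begin{proof}[Proof of Theorem \ref{main} assuming Proposition \ref{reduction}]
Take $s=0$, $M=\Z^d$, $H=\LL$ and $z=\exp(\LL^c)$. The proposition replaces each $\Lambda$ by $\nu_z$, with an acceptable error. By Lemmas \ref{lm:model}, \ref{lm:dens} and \ref{lm:betap}, the resulting sum is $\beta_\infty\prod_p\beta_p+O(X^{d-2}/z)$.
\end{proof}

\section{Proof of Proposition \ref{reduction}}
\subsection{Adapted coordinates}\label{sec:coord}
Let $U$ and $P$ be orthogonal subspaces of $\Q^d$, of dimensions $3$ and $2$, spanned by integer vectors of size $H^{O(1)}$. When only one of them is specified, we choose the other arbitrarily. The Gram--Schmidt process gives an orthogonal basis $b_1,\ldots,b_d\in\Z^d$ of $\Q^d$, of size $H^{O(1)}$, with
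$$U=\langle b_1,b_2,b_3\rangle,\qquad P=\langle b_{d-1},b_d\rangle.$$
Multiply $b_2,\ldots,b_d$ by $Q(b_1)$, let $m$ be the index of $\sum_i\Z b_i$ in $\Z^d$, and write $x=m^{-1}\sum_iy_ib_i$. Every $x\in\Z^d$ has integer coordinates $y$, and the equation $Q(x)=N$ becomes
\begin{equation}\label{diag}
y_1^2+c_2y_2^2+\cdots+c_dy_d^2=Y^2.
\end{equation}
Here $Y^2$ and the $c_i\leq H^{O(1)}$ are positive integers, and $X\ll Y\ll H^{O(1)}X$.

We identify $x$ with $y$, and let $\Sigma\supset S_N$ be the set of integer solutions of \eqref{diag}. Put $y'=(y_1,\ldots,y_{d-2})$ and $\Y=(\Z\cap[-Y,Y])^{d-2}$.

\begin{lm}\label{lm:transfer}
Fix $\rho>1$. If $Z\geq0$ depends only on $y'$, then
$$\sum_{y\in\Sigma}Z(y')\ll H^{O(1)}X^{d-2}\big(\E_{\Y}Z^\rho\big)^{1/\rho}.$$
In particular $|\Sigma|\ll H^{O(1)}X^{d-2}$.
\end{lm}
\begin{proof}
Let $r_1(n)$ and $r_2(n)$ count the representations of $n$ by $y_1^2+c_2y_2^2$ and by $c_{d-1}y_{d-1}^2+c_dy_d^2$. Counting ideals in an imaginary quadratic field gives $r_1(n)\ll\tau(n)$ and $r_2(n)\ll\tau(c_{d-1}n)$ for $n\geq1$. By H\"older's inequality it suffices to show, for fixed $k$, that
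$$\sum_{y'\in\Y}r_2(Y^2-y_1^2-\cdots-c_{d-2}y_{d-2}^2)^k\ll H^{O(1)}Y^{d-2}.$$
Once $y_3,\ldots,y_{d-2}$ are fixed, the sum has the form $\sum_nr_1(n)r_2(n_0-n)^k$ with $n_0\leq Y^2$. This is $\ll H^{O(1)}Y^2$, by Cauchy--Schwarz and the moments of $\tau$.
\end{proof}

Let $\psi$ be an $H$-form and take $P\subset\ker\dot\psi$. Each value of $\psi$ occurs on a proportion $O(1/X)$ of $\Y$. Hence, for any $h\geq0$ supported on the positive integers,
\begin{equation}\label{oneform}
\sum_{x\in S_N}h(\psi(x))\ll H^{O(1)}X^{d-2}\big(\E_{n\in[X]}h(n)^2\big)^{1/2}.
\end{equation}

\subsection{Reflections}
We regard $v\in\Z^3$ as the vector of $U$ with coordinates $(v_1,v_2,v_3,0,\ldots,0)$. For $v\neq0$ put
$$q_v=v_1^2+c_2v_2^2+c_3v_3^2,\qquad \lambda_v(y)=v_1y_1+c_2v_2y_2+c_3v_3y_3.$$
The reflection in $v$, and a lattice on which it is integral, are
$$\sigma_vy=y-\frac{2\lambda_v(y)}{q_v}v,\qquad \Gamma_v=\{y:q_v\mid\lambda_v(y)\}.$$
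We use this notation on both $\Z^d$ and $\Z^{d-2}$. The map $\sigma_v$ is an involution that preserves $\Gamma_v$ and the form in \eqref{diag}, so it permutes $\Sigma\cap\Gamma_v$. Set $W_v=q_v1_{\Gamma_v}$.

Let $\kappa>0$ be a small absolute constant, and let $V$ be an integer with
\begin{equation}\label{range}
(c_2c_3\LL)^{1/\kappa}\leq V\leq X^{1/20}.
\end{equation}
Let $\V$ be the set of primitive $v\in[V]^3$ for which $q_v$ has no prime factor up to $V^\kappa$. For fixed $v_2,v_3$, the polynomial $q_v$ has at most $\min(2,p-1)$ roots $v_1$ modulo $p$. So the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} leaves $\gg V/\log^2V$ values of $v_1$. An imprimitive vector that survives is divisible by a prime exceeding $V^\kappa$, and there are $O(V^{3-2\kappa})$ of those. Thus
$$|\V|\gg V^3/\log^2V.$$

We call $\B\subset\V^2$ \emph{thin} if, for each $v$, the vectors $v'$ with $(v,v')\in\B$ lie on $O(1)$ planes. A thin set has density $O(\log^2V/V)$ in $\V^2$.

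\begin{lm}\label{lm:thin}
Let $\ell,\ell'$ be nonzero linear forms, and suppose that $\ell'$ does not vanish on $U$. The pairs $(v,v')$ for which $\ell\circ\sigma_v$ is proportional to $\ell'\circ\sigma_{v'}$ form a thin set.
\end{lm}
\begin{proof}
We have $\ell'\circ\sigma_{v'}=\ell'-2q_{v'}^{-1}\ell'(v')\lambda_{v'}$. So for such a pair, either $\ell'(v')=0$, or $\lambda_{v'}$ lies in the span of $\ell'$ and $\ell\circ\sigma_v$. The map $v'\mapsto\lambda_{v'}$ is linear and injective, so each alternative confines $v'$ to a plane.
\end{proof}

The next lemma says that the lattices $\Gamma_v$ cover the integer points evenly.

\begin{lm}\label{lm:variance}
We have $\E_\Y|\E_{v\in\V}W_v-1|^2\ll V^{-\kappa/2}$. If $\B$ is thin, then the function
$$Z_\B=\E_{v,v'\in\V}1_\B(v,v')W_vW_{v'}$$
satisfies $\E_\Y Z_\B\ll V^{-\kappa/2}$.
\end{lm}
\begin{proof}
For $v\in\V$, the integer $q_v$ is coprime to $c_2c_3$, and $v$ is primitive. Hence $y\mapsto e(\lambda_v(y)/q_v)$ generates a cyclic group of characters of order $q_v$, and $W_v$ is the sum of the characters in this group. So $W_v$ has mean $1$, and the mean of $W_vW_{v'}$ is the order $h(v,v')$ of the intersection of two such groups. The size and the period of $W_vW_{v'}$ are at most $V^6$, so averages over $\Y$ differ from these means by $O(V^{12}/Y)$. Both assertions will therefore follow from
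\begin{equation}\label{gcd}
\E_{v,v'\in\V}\big(h(v,v')-1\big)\ll V^{-\kappa/2}.
\end{equation}

Fix $v$. If $h(v,v')=h>1$, then $h\mid q_v$. This forces $h>V^\kappa$ and leaves $O(1)$ choices for $h$. The characters $e(\lambda_v/h)$ and $e(\lambda_{v'}/h)$ generate the same group, so $v'$ lies in the lattice $\Z v+h\Z^3$, of determinant $h^2$.

The vector product of any two elements of this lattice is divisible by $h$. Its successive minima therefore satisfy $m_1m_2\geq h$. If $m_2>2V$, the only possible $v'$ is $v$ itself. Otherwise the number of $v'$ is
$$\ll\prod_{i=1}^3(1+V/m_i)\ll V^2/h+V^3/h^2.$$
As $h\leq q_v\ll V^{2+\kappa}$, each $h$ contributes $\ll h+V^2+V^3/h\ll V^{3-\kappa}$ to the sum of $h(v,v')-1$ over $v'$. Dividing by $|\V|$ gives \eqref{gcd}.
\end{proof}

\begin{lm}\label{lm:cs}
Let $G,\Phi$ be functions on $\Sigma$ bounded by $1$, with $G$ independent of $y_1,y_2,y_3$. Let $\B$ be thin. Then
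$$\Big|\sum_{y\in\Sigma}G(y)\Phi(y)\Big|^2\ll H^{O(1)}X^{d-2}\Big(V^{-c}X^{d-2}+V^6\max_{(v,v')\in\V^2\setminus\B}\Big|\sum_{y\in\Omega\cap\Gamma_v\cap\Gamma_{v'}}\Phi(\sigma_vy)\overline{\Phi(\sigma_{v'}y)}\Big|\Big)$$
with $\Omega=\Sigma$. If $\Phi$ is a function of $y'$, defined and bounded by $1$ on $\Z^{d-2}$, the same holds with $\Omega=\Y$.
\end{lm}
\begin{proof}
By Lemmas \ref{lm:transfer} and \ref{lm:variance}, inserting the weight $\E_vW_v$ changes $\sum_\Sigma G\Phi$ by $O(H^{O(1)}V^{-\kappa/4}X^{d-2})$. Since $\sigma_v$ permutes $\Sigma\cap\Gamma_v$ and leaves $G$ unchanged,
$$\sum_\Sigma G\Phi\,\E_vW_v=\sum_\Sigma G\cdot T\Phi,\qquad\text{where }T\Phi(y)=\E_vW_v(y)\Phi(\sigma_vy).$$
Next,
$$\Big(\sum_\Sigma|T\Phi|\Big)^2\ll H^{O(1)}X^{d-2}\sum_\Omega|T\Phi|^2.$$
This is Cauchy--Schwarz when $\Omega=\Sigma$, and Lemma \ref{lm:transfer} with $\rho=2$ when $\Omega=\Y$.

Expand the square. The pairs outside $\B$ give the second term in the statement. The pairs in $\B$ contribute at most $\sum_\Omega Z_\B$. If $\Omega=\Y$, Lemma \ref{lm:variance} bounds this directly. If $\Omega=\Sigma$, apply Lemma \ref{lm:transfer} with $\rho=1+\kappa/24$. Since $Z_\B\leq V^6$, we have $\E_\Y Z_\B^\rho\leq V^{\kappa/4}\E_\Y Z_\B\ll V^{-\kappa/4}$, which suffices.
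\end{proof}

\subsection{A generalised von Neumann theorem}
\begin{prop}\label{gvn}
Let $\psi_1,\ldots,\psi_t$ be a system of $H$-forms of finite complexity with $\dim\ker[t]\geq2$. Let $f_1,\ldots,f_t$ be supported on $[X]$ and bounded by $1$. Suppose that $\|f_1\|_{U^{2t}[X]}\leq\delta$, where $1/X\leq\delta\leq1$. Then, uniformly in $\theta\in\R^d$,
$$\sum_{x\in S_N}e(\theta\cdot x)\prod_{i=1}^tf_i(\psi_i(x))\ll H^{O(1)}\delta^cX^{d-2}.$$
\end{prop}
\begin{proof}
Choose a plane $P\subset\ker[t]$. As $\dot\psi_1\neq0$ and $d\geq5$, we can choose $U\subset P^\perp$ on which $\dot\psi_1$ does not vanish. The indicator of $S_N$ in $\Sigma$ is that of a sublattice, and so is an average of linear phases in $y$. It is therefore enough to bound $\sum_\Sigma G\Phi$, where $G$ is a linear phase in $y_{d-1},y_d$ and
$$\Phi(y')=e(\theta'\cdot y')\prod_if_i(\psi_i(y')).$$

Let $\B$ be the set of pairs for which $\dot\psi_1\circ\sigma_v$ is proportional to some $\dot\psi_i\circ\sigma_{v'}$. If $\dot\psi_i$ vanishes on $U$, it is fixed by both reflections, and finite complexity rules out such a proportionality. So $\B$ is thin by Lemma \ref{lm:thin}. We apply Lemma \ref{lm:cs} with $\Omega=\Y$.

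For $(v,v')\notin\B$, the inner sum involves $2t$ forms on $\Z^{d-2}$. The linear part of $\phi=\psi_1\circ\sigma_v$ is proportional to none of the others. We reduce modulo a prime $p_0$ with $10Y<p_0\ll(HV)^{O(1)}X$, and regard the $f_i$ as functions on $\F_{p_0}$. We take $p_0$ large enough that no new proportionality arises, and that on $\Y$ a form is congruent to an element of $[X]$ only when it equals that element.

The product of $1_\Y$, $1_{\Gamma_v\cap\Gamma_{v'}}$ and the linear phase has Fourier coefficients on $\F_{p_0}^{d-2}$ of total mass $O(\LL^{d-2})$. Each character in this expansion is a function of a linear form. If that form is a multiple of $\dot\phi$, we absorb the character into $f_1$, which does not change its Gowers norm. Otherwise we count it as one more form.

There are now at most $2t$ forms besides $\phi$. The generalised von Neumann inequality over $\F_{p_0}$ (see \cite[Appendix C]{GT} or \cite[Section 2]{GW}) bounds the average by $\|f_1\|_{U^{2t}(\F_{p_0})}\ll\delta$. So the inner sum is $\ll(HV)^{O(1)}\delta X^{d-2}$, and
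$$\Big|\sum_\Sigma G\Phi\Big|^2\ll H^{O(1)}X^{2d-4}\big(V^{-c}+V^{O(1)}\delta\big).$$
Take $V$ to be a small power of $1/\delta$. If the lower bound in \eqref{range} fails, the proposition is trivial.
\end{proof}

\subsection{Systems with one class}\label{sec:base}
We prove Proposition \ref{reduction} by induction on the number $r$ of classes, for all $t$ and $s$ at once. Here we treat $r=1$, that is, $\dim\ker[t]\geq2$.

We first replace $\Pi_{[t]}$ by $\Pi^w_{[t]}$. For $x\in M$, let $\varpi(x)$ be the number of pairs $(i,p)$ with $i\in R$, $p\leq z$ and $p\mid\psi_i(x)$. Up to a constant factor of size $\LL^{O(1)}$, the function $1_M\Pi^z_R$ is the indicator of the conditions
$$x\in M,\qquad \psi_i(x)\in[X]\quad(i\in R),\qquad\varpi(x)=0.$$
Let $m=\lceil2\log z\rceil$. Under the first two conditions, the Bonferroni inequalities give
$$\Big|1_{\varpi=0}-\sum_{j<m}(-1)^j\binom\varpi j\Big|\leq\binom\varpi m\leq2^{-m}3^\varpi\leq z^{-1}\prod_{i\in R}\tau(\psi_i(x))^2.$$
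By H\"older's inequality and \eqref{oneform}, this error contributes $O(H^{O(1)}z^{-1}X^{d-2})$.

The truncated sum, restricted to $M$, is a signed sum of $\exp(O(\log^2z))$ indicators of cosets of lattices. Each is a combination of linear phases of total mass at most $1$. On $M$, each factor $1_{[X]}(\psi_i(x))$ is an integral of linear phases of total mass $O(\LL)$.

Write $\Pi_{[t]}-\Pi^w_{[t]}$ as a sum of $t$ products, each containing one factor $\Lambda-\nu_w$. After dividing each function by $O(\LL)$, we may apply Proposition \ref{gvn} and Theorem \ref{unif}. The total is
$$\ll H^{O(1)}\exp\big(O(\log^2z)-c\LL^{\gamma_{2t}}\big)X^{d-2},$$
which is $O(H^{O(1)}z^{-1}X^{d-2})$ when $\log z\leq\LL^{\gamma_{2t}/3}$.

It remains to replace $\Pi^w_{[t]}$ by $\Pi^z_{[t]}$. Lemma \ref{lm:model} evaluates both sums. The two main terms are $O(\LL^{O(1)}X^{d-2})$, and their Euler factors differ only for $z<p\leq w$. We may assume that $z$ exceeds a large power of $H$. Such a prime then does not divide the index of $M$, and $\psi_1,\ldots,\psi_t$ still have finite complexity modulo $p$. By Lemmas \ref{lm:dens} and \ref{lm:betap}, both Euler factors are $1+O(p^{-2})$. The two sums therefore differ by $O(H^{O(1)}z^{-1}X^{d-2})$, as required.

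\subsection{The inductive step}
Let $r\geq2$, and choose a three-dimensional space $U\subset\ker I_1$ as in Section \ref{sec:coord}. Let $K$ be the set of $i\leq t$ for which $\dot\psi_i$ vanishes on $U$, and let $J=[t]\setminus K$. Then $J\subset I_2\cup\cdots\cup I_r$, and
$$(\Pi_{[t]}-\Pi^z_{[t]})\Pi^z_R=(\Pi_K-\Pi^z_K)\Pi^z_{J\cup R}+\Pi_K(\Pi_J-\Pi^z_J)\Pi^z_R.$$
The first term is covered by Section \ref{sec:base}.

To the second term we apply Lemma \ref{lm:cs} with $\Omega=\Sigma$. Up to normalising powers of $\LL$, we take
$$G=\Pi_K,\qquad\Phi=1_M(\Pi_J-\Pi^z_J)\Pi^z_R.$$
Let $\B$ be the set of pairs for which $\dot\psi_i\circ\sigma_v$ is proportional to $\dot\psi_{i'}\circ\sigma_{v'}$ for some $i,i'\in J$. It is thin by Lemma \ref{lm:thin}.

Fix $(v,v')\notin\B$ and put $g=\sigma_{v'}\sigma_v$. On substituting $x=\sigma_vy$, the inner sum of Lemma \ref{lm:cs} becomes
\begin{equation}\label{doubled}
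\sum_{x\in S_N\cap M'}(\Pi_J-\Pi^z_J)(x)\,(\Pi_J-\Pi^z_J)(gx)\,\Pi^z_R(x)\,\Pi^z_R(gx),
\end{equation}
where $M'=M\cap g^{-1}M\cap\sigma_v(\Gamma_v\cap\Gamma_{v'})$ has index $(HV)^{O(1)}$ in $\Z^d$. As $g$ is an isometry, the $\psi_i\circ g$ are $(HV)^{O(1)}$-forms. They take integer values on $M'$.

Consider the doubled system formed by the $\psi_i$ and $\psi_i\circ g$ with $i\in J$. It has finite complexity by the definition of $\B$. For $2\leq j\leq r$, let $I'_{j-1}$ index its forms that come from $I_j\cap J$. The map $g$ fixes every vector orthogonal to $v$ and $v'$. Hence
$$\ker I'_{j-1}\supset\ker I_j\cap\langle v,v'\rangle^\perp,\qquad\text{so}\qquad\dim\ker I'_{j-1}\geq\dim\ker I_j-2.$$
The doubled system is therefore layered with $r-1$ classes, and so are its subsystems.

The identity $(a-b)(a'-b')=(aa'-bb')-(a-b)b'-b(a'-b')$ splits \eqref{doubled} into three sums covered by the inductive hypothesis. So \eqref{doubled} is $\ll(HV)^{O(1)}z^{-c}X^{d-2}$, and
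$$\Big|\sum_\Sigma G\Phi\Big|^2\ll H^{O(1)}X^{2d-4}\big(V^{-c}+V^{O(1)}z^{-c}\big).$$
Take $V$ to be a small power of $z$. Again the desired bound is trivial if \eqref{range} fails. This proves Proposition \ref{reduction}.\qed

\section{Proof of Theorem \ref{second}}
We keep the notation of Section 2. Choose successively rational planes $E_j\subset\ker I_j$ of bounded height, with $E_j$ orthogonal to $E_1,\ldots,E_{j-1}$. This is possible because $\dim\ker I_j\geq2j$. Let $J_j$ be the set of $i$ for which $E_j$ is the first of these planes on which $\dot\psi_i$ vanishes. Let $J_{r+1}$ be the set of remaining indices, so that $|J_{r+1}|\leq1$.

Put $z=\exp(\LL^c)$, where $c$ is admissible in Proposition \ref{reduction} for all systems of at most $2^rt$ forms. Put $\epsilon=c/(2r+4)$ and $k=\lceil C_1\log\LL\rceil$, where $C_1$ is a large constant.

\subsection{Rotations of a plane}
This construction adapts the use of Gaussian integers in \cite{GP}. Let $e_1,e_2\in\Z^d$ span $E_j$, and define the integer matrix
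$$A_jx=2B(x,e_1)e_2-2B(x,e_2)e_1.$$
It is skew-adjoint and vanishes on $E_j^\perp$. On $E_j$ its square is $-\Delta_j$, where $\Delta_j=4Q(e_1)Q(e_2)-4B(e_1,e_2)^2>0$. For a prime $p=a^2+\Delta_jb^2$, put
$$g_p=1+p^{-1}(2abA_j+2b^2A_j^2).$$
This is the identity on $E_j^\perp$ and the rotation $(a+bA_j)^2/p$ on $E_j$.

For large $p$ of this shape, the eigenvalues $0,\pm\sqrt{-\Delta_j}$ lie in $\Z_p$ and are distinct modulo $p$. Hence
$$\Z_p^d=\Z_p\xi_p\oplus\Z_p\xi'_p\oplus\ker A_j,$$
where $\xi_p,\xi'_p$ are isotropic eigenvectors. We label them so that the eigenvalues of $g_p$ on $\xi_p$ and $\xi'_p$ have valuations $-1$ and $1$ respectively.

Let $D_j$ be a product of $k$ distinct primes $p=a^2+\Delta_jb^2$ with $\LL^{j\epsilon}<\log p\leq\LL^{(j+1)\epsilon}$. Primes of this shape have positive density, by Chebotarev's theorem and \cite[Section 9]{Cox}. Their reciprocals in this range thus have sum $\gg\log\LL$. Put $D=D_1\cdots D_r$, and note that $D\leq\exp(\LL^{c/2})$.

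Let $M$ be the lattice of $u\in\Z^d$ whose $\xi_p$-coordinate is divisible by $p$ for every $p\mid D$. Let
$$\A_j=\Big\{\prod_{p\mid m}g_p:m\mid D_j\Big\},\qquad\A=\A_1\cdots\A_r.$$
The valuations of the eigenvalues show that $|\A_j|=2^k$. Each $g_p$ commutes with all the $A_j$, and is invertible over $\Z_{p'}$ for $p'\neq p$. So for $g\in\A$, the lattice $gM$ lies in $\Z^d$ and has index $D$. At each $p\mid D$ it is defined by one of the congruences $B(x,\xi_p)\equiv0$ or $B(x,\xi'_p)\equiv0\pmod p$.

For a function $F$ on $S_N$, define
$$\T(F)=\E_{g\in\A}\sum_{u\in S_N\cap M}F(gu).$$

\subsection{The main term}
We have $\dot\psi_i=B(\cdot,\zeta_i)$, where $Q(\zeta_i)$ is a nonzero rational of bounded height. For $p\mid D$, it follows that $\dot\psi_i$ is proportional modulo $p$ to neither $B(\cdot,\xi_p)$ nor $B(\cdot,\xi'_p)$.

Apply Lemma \ref{lm:model} to $gM$. By Lemma \ref{lm:dens}, the Euler factor at each $p\mid D$ is $p^{-1}+O(p^{-2})$. Since $\sum_{p\mid D}1/p=o(1)$, we obtain
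\begin{equation}\label{maint}
\T(\Pi^z_{[t]})=(1+o(1))D^{-1}\beta_\infty\prod_p\beta_p\gg_\delta X^{d-2}/D.
\end{equation}
The same lemmas, with no forms, give $|S_N\cap M|\ll X^{d-2}/D$.

\subsection{The error term}
We have
$$\Pi_{[t]}-\Pi^z_{[t]}=\sum_{j=1}^{r+1}\Pi_{J_1}\cdots\Pi_{J_{j-1}}\Phi_j,\qquad\Phi_j=(\Pi_{J_j}-\Pi^z_{J_j})\prod_{l>j}\Pi^z_{J_l}.$$
Write $g=\alpha_1\cdots\alpha_r$ with $\alpha_l\in\A_l$. The planes are orthogonal, so $g=1+\sum_l(\alpha_l-1)$. In particular $\Pi_{J_l}(gu)$ does not depend on $\alpha_l$. Applying Cauchy--Schwarz once for each of $\alpha_1,\ldots,\alpha_{j-1}$ gives
$$|\T(\Pi_{J_1}\cdots\Pi_{J_{j-1}}\Phi_j)|^{2^{j-1}}\ll\LL^{O(1)}|S_N\cap M|^{2^{j-1}-1}\,\E\sum_{u\in S_N\cap M}\ \prod_{\omega\in\{0,1\}^{j-1}}\Phi_j(g_\omega u).$$
Here $g_\omega=\alpha_1^{(\omega_1)}\cdots\alpha_{j-1}^{(\omega_{j-1})}\alpha_j\cdots\alpha_r$, and all the rotations are chosen independently.

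Consider the system of forms $\psi_i\circ g_\omega$ with $i\in J_j$. Its kernel has dimension at least $2$. Indeed, for $j\leq r$ the kernel contains $E_j$. For $j=r+1$ the linear parts depend affinely on $\omega$, so they span a space of dimension at most $r+1$. This is at most $d-2$, because $2r\leq d$ and $d\geq5$.

Suppose that two of these forms have proportional linear parts. Their labels $\omega$ must differ in some coordinate $l<j$. Both linear parts are nonzero on $E_l$, so $\alpha_l^{(0)}$ determines the restriction of $\alpha_l^{(1)}$ to $E_l$ up to sign. This event has probability $O(2^{-k})$, and when it occurs we bound the product by $\LL^{O(1)}$.

Otherwise the system has finite complexity. We expand the product and use Proposition \ref{reduction}, with $H=D^{O(1)}$, to replace every $\Lambda$ by $\nu_z$. The resulting terms cancel, so the sum over $u$ is $\ll D^{O(1)}z^{-c}X^{d-2}$. Altogether
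$$\T(\Pi_{[t]}-\Pi^z_{[t]})\ll\LL^{O(1)}\big(2^{-k}+D^{O(1)}z^{-c}\big)^{2^{-r}}X^{d-2}/D,$$
where the exponents do not depend on $C_1$. For $C_1$ large, this is $o(X^{d-2}/D)$.

\subsection{Counting the solutions}
By \eqref{oneform}, only $O(X^{d-2-1/5})$ points of $S_N$ make some $\psi_i$ a proper prime power. Only $O(X^{d-3})$ points have $A_jx=0$ for some $j$. Let $\mathcal P$ be the set of the other points at which every $\psi_i$ is prime. By \eqref{maint} and the preceding estimate, some lattice $gM$ contains $\gg_\delta X^{d-2}\LL^{-t}/D$ points of $\mathcal P$.

Every $x\in gM$ satisfies $D_j\mid Q(A_jx)$ for all $j$. The sum of $1/D_j$ over all allowed $D_j$ is at least $(c'\log\LL)^k/k!\geq\LL^{-O(1)}$, for some constant $c'>0$. Summing over $D_1,\ldots,D_r$ therefore gives
$$\sum_{x\in\mathcal P}\prod_{j=1}^r\tau(Q(A_jx))\gg_\delta X^{d-2}\LL^{-O(1)}.$$

On the other hand, $Q(A_jx)$ is a positive definite binary form in $2B(x,e_1)$ and $2B(x,e_2)$. H\"older's inequality, Lemma \ref{lm:transfer} with $P\subset E_j^\perp$, and the moments of $\tau$ give
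$$\sum_{x\in S_N}\prod_{j=1}^r\tau(Q(A_jx))^2\ll X^{d-2}\LL^{O(1)}.$$
By Cauchy--Schwarz, $|\mathcal P|\gg_\delta X^{d-2}\LL^{-O(1)}$. This proves Theorem \ref{second}.\qed

\appendix
\section{Analysis of the local factors}
For a set $E\subset\Z_p^d$ defined by congruences, put
$$\mu_p(E)=\lim_{m\to\infty}p^m\int_E1_{p^m\mid Q(x)-N}\,dx=\sum_{j\geq0}\ \sum_{a\in(\Z/p^j\Z)^*}\int_Ee\Big(\frac{a(Q(x)-N)}{p^j}\Big)dx.$$
The bound for Gauss sums shows that the $j$th term is $O_E(p^{j(1-d/2)})$, so the limit exists. For $E=\Z_p^d$ the implied constant depends only on $Q$. Thus $\mu_p(\Z_p^d)\ll1$ uniformly in $N$, and rescaling gives $\mu_p(p\Z_p^d)\ll p^{2-d}$. In this notation $\beta_p=\int\prod_i\Lambda_p(\psi_i)\,d\mu_p$.

\begin{lm}\label{lm:dens}
Let $p\nmid2\det(2B)$, and let $E$ be the preimage of an affine subspace of $\F_p^d$ of codimension $j$. Then $\mu_p(E)$ equals $1+O(p^{-2})$ if $j=0$, equals $p^{-1}+O(p^{-2})$ if $j=1$, and is $O(p^{-2})$ if $j=2$.
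\end{lm}
\begin{proof}
By Hensel's lemma, each nonzero solution of $Q(x)\equiv N\pmod p$ carries mass $p^{1-d}$. The zero class carries mass $O(p^{-3})$. On the subspace, $Q-N$ is a polynomial in $d-j$ variables whose quadratic part has rank $\rho\geq d-2j\geq1$. By the evaluation of Gauss sums, it has $p^{d-j-1}(1+O(p^{1-\lceil\rho/2\rceil}))$ zeros.
\end{proof}

\begin{lm}\label{lm:betap}
If $p\nmid2\det(2B)$ and $\psi_1,\ldots,\psi_t$ are $p$-integral and have finite complexity modulo $p$, then $\int\prod_i\Lambda_p(\psi_i)\,d\mu_p=1+O(p^{-2})$.
\end{lm}
\begin{proof}
By Lemma \ref{lm:dens} and inclusion-exclusion, the set where $p\nmid\prod_i\psi_i$ has measure $1-t/p+O(p^{-2})$. Multiply by $(1-1/p)^{-t}$.
\end{proof}

\section{Sieving on the ellipsoid}
\begin{lm}\label{lm:equi}
Let $K\subset\R^d$ be an intersection of $O(1)$ half-spaces, let $q\geq1$ and let $a\in\Z^d$. Then
$$|\{x\in S_N\cap K:x\equiv a\ (\mathrm{mod}\ q)\}|=\int_{\substack{Q(x)=N\\x\in K}}\frac{d\sigma}{|\nabla Q|}\ \prod_p\mu_p(a+q\Z_p^d)+O(q^{O(1)}X^{d-2-c}).$$
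\end{lm}
\begin{proof}
This is the classical circle method in five or more variables. We check the uniformity. Let $\eta>0$ be small. Near the ellipsoid, $1_K$ lies between two smooth compactly supported weights that vary at scale $X^{1-\eta}$. On the ellipsoid they differ only in $O(1)$ slabs of that width, and each slab contributes $O(X^{d-2-\eta})$ to the integral. It suffices to treat one such weight. Its product with the congruence condition is an integral of linear phases of total mass $X^{O(\eta)}$.

Write $\alpha=b/m+\beta$, with $(b,m)=1$, $m\leq X$ and $|\beta|\leq1/(mX)$. Weyl's inequality gives, uniformly in $\theta$,
$$\sum_{|x|_\infty\leq CX}e(\alpha Q(x)+\theta\cdot x)\ll X^{d+\eta}(m+mX^2|\beta|)^{-d/2}.$$
The arcs with $m+mX^2|\beta|>X^{1/10}$ therefore contribute $O(X^{d-2-1/20+O(\eta)})$.

The remaining arcs have measure $O(X^{-2+1/5})$. On them we split the sum into classes modulo $mq$ and replace it by an integral, with error $O(qX^{d-1+1/10+\eta})$. The complete sums and oscillatory integrals decay with the same exponent $d/2$, so completing the singular series and integral costs $O(X^{d-2-1/20+O(\eta)})$. Taking $\eta$ small finishes the proof.
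\end{proof}

\begin{lm}\label{lm:model}
Let $H\leq w$, and let $\psi_1,\ldots,\psi_k$ be $H$-forms that take integer values on a lattice $M\subset\Z^d$ of index at most $H$. Let $2\leq z_1,\ldots,z_k\leq w$. Then
$$\sum_{x\in S_N\cap M}\prod_{i=1}^k\nu_{z_i}(\psi_i(x))=\beta_\infty\prod_p\int_{M\otimes\Z_p}\ \prod_{i:\,z_i\geq p}\Lambda_p(\psi_i)\,d\mu_p+O(X^{d-2}/w),$$
where $\beta_\infty$ is defined from these forms as in Theorem \ref{main}.
\end{lm}
\begin{proof}
Choose $q\leq H^{O(1)}$, divisible by all primes below a large constant, with the following properties. First, $q\Z^d\subset M$. Second, for $p\mid q$ and $x\in M$, the class of $x$ modulo $q$ determines each $\psi_i(x)$ modulo $p$. Third, for $p\nmid q$, each $\dot\psi_i$ is $p$-integral and nonzero modulo $p$.

Fix a class modulo $q$ contained in $M$, and consider the points of $S_N$ in this class at which all the forms are positive. For $p\nmid q$ we sift out the set $E_p$ on which $p\mid\psi_i(x)$ for some $i$ with $z_i\geq p$. By Lemma \ref{lm:dens}, its density $\mu_p(E_p)/\mu_p(\Z_p^d)$ is $O(1/p)$ and at most $1/2$. By Lemma \ref{lm:equi}, the remainder for a squarefree modulus $m$ is $O((qm)^{O(1)}X^{d-2-c})$.

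We apply the fundamental lemma \cite[Lemma 6.3]{IK}, with level a small power of $X$. It gives the expected main term with relative error $O(\exp(-c\LL^{9/10}))$, and the remainders total $O(X^{d-2-c})$. Now sum over the classes, whose main terms total $O(X^{d-2})$, and restore the normalising factor $\LL^{O(1)}$.
\end{proof}

\end{document}
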